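\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[Least-perimeter partitions into many cells]{Least-perimeter partitions of the sphere and of Gaussian space into many cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The least perimeter of a partition of the sphere $\Sp^d$ into $q$ cells of equal volume is determined up to a factor which tends to $1$ as $d\to\infty$, uniformly in $q\geq 2$. It is asymptotic to the expected perimeter of the Voronoi tessellation of $q$ independent uniform points. No convexity, connectedness or symmetry of the cells is assumed. The lower bound comes from averaging the Gaussian multi-bubble inequality over M\"obius transformations. Small unequal volumes are treated as well. As a consequence, the least Gaussian perimeter of a partition of $\R^d$ into $q$ cells of equal measure is $(1+o(1))\sqrt{d(q^{2/d}-1)/2}$ whenever $d,q\to\infty$.
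\end{abstract}

\maketitle

\section{Introduction}

How should a space be divided into cells of equal volume if the walls are to have the least possible area? For $\R^3$ this is Kelvin's problem \cite{Kelvin}, and for the plane it is answered by the honeycomb theorem \cite{HalesPlane}. On the unit sphere $\Sp^d$ the answer depends on the number $q$ of cells. For $d=2$, the cases $q=3$, $4$ and $12$ were solved in \cite{Masters}, \cite{Engelstein} and \cite{HalesSphere}, and numerical candidates for other $q$ are given in \cite{CoxFlikkema}. In general dimension, the central result is the Gaussian multi-bubble theorem of Milman and Neeman \cite{MN}. It identifies the optimal partitions of Gaussian $\R^n$ into $q\leq n+1$ cells. By passing to cones, it also solves the equal-volume problem on $\Sp^d$ for $q\leq d+2$. For a few cells of unequal volumes, see \cite{MNsphere,MNquintuple}.

For larger $q$ there are two standard lower bounds. The first applies the spherical isoperimetric inequality to each cell and ignores that the cells must fit together. The second is the Gaussian bound, which stays valid for all $q$ but ignores the dimension. When $q$ is exponential in $d$, neither of them matches a known construction, and to our knowledge the leading term of the least perimeter has not been determined.

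We determine it for all $q$ at once. In high dimensions no partition into equal volumes is noticeably better than the Voronoi tessellation of $q$ random points, and the perimeter of that tessellation can asymptotically be attained with exactly equal volumes (Theorem~\ref{thm:equal}). With the area of the equator as the unit, the least perimeter is
\[
(1+o(1))\sqrt{\pi d\,(q^{2/d}-1)}
\]
as $d,q\to\infty$ in an arbitrary manner. This is $\sqrt2$ times the isoperimetric bound. The same factor governs small unequal volumes, provided they are at least exponential in $-d$ (Theorem~\ref{thm:unequal}). We also obtain the asymptotic solution of the equal-measure Gaussian problem beyond the range $q\leq n+1$ (Theorem~\ref{thm:gauss}). These results are asymptotic. They do not identify the minimizers for given $d$ and $q$.

The closest earlier work is that of Novaga and Song \cite{NS}. They showed that the best convex lattice tile of $\R^d$ has asymptotically $\sqrt2$ times the surface area of a ball of the same volume. For the typical Poisson--Voronoi cell this constant had appeared in \cite{HHRT}. We use two ideas from \cite{NS}. One is to bound the Gaussian multi-bubble profile by a sum over the cells. The other is to average this bound and then replace each cell by a ball. In \cite{NS} the average is over translates of a narrow Gaussian density. On the sphere we instead magnify the partition by M\"obius transformations before passing to cones. Since these maps send caps to caps, the resulting integral can be estimated uniformly in the size of the cells.

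\section{Spherical partitions and their perimeter}

\subsection{The partition problem}

Let $d\geq3$, let $\sigma$ be the uniform probability measure on $\Sp^d\subset\R^{d+1}$, and put $e=(1,0,\ldots,0)$. By the \emph{area} of a subset of $\Sp^d$ we mean its $(d-1)$-dimensional Hausdorff measure divided by that of a great subsphere. A \emph{partition} $\cA=(A_1,\ldots,A_q)$ consists of disjoint Borel sets of finite perimeter which cover $\Sp^d$ up to a null set. The cells need not be connected. The \emph{walls} are the reduced boundaries of the cells. The area of their union is denoted by $\Per(\cA)$, and it equals half the sum of their areas; see \cite{Maggi}. For a probability vector $v$ we put
\[
P_d(v):=\inf\{\Per(\cA):\sigma(A_i)=v_i\text{ for all }i\},\qquad P_d(q):=P_d(1/q,\ldots,1/q).
\]
The letters $c,C$ denote positive absolute constants which may change from line to line.

A uniform point of $\Sp^d$ can be written as $he+\sqrt{1-h^2}\,w$. Here $w$ is uniform on $\Sp^{d-1}\subset e^\perp$, and $h$ is independent of $w$ with density
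\begin{equation}\label{eq:density}
f(h)=c_d(1-h^2)^{\frac d2-1},\qquad c_d=\frac{\Gamma(\frac{d+1}2)}{\sqrt\pi\,\Gamma(\frac d2)}=\sqrt{\frac d{2\pi}}\,\big(1+O(1/d)\big);
\end{equation}
see, for example, \cite[Lemma 4.1]{KT}. The number $c_d$ is also the ratio of the Hausdorff measures of $\Sp^{d-1}$ and $\Sp^d$. For $0<t<1$, let $\alpha(t)$ be the angular radius of a cap of measure $t$, and put
\[
I(t):=\sin^{d-1}\alpha(t),\qquad \lambda(t):=\cot\alpha(t).
\]
Thus $I(t)$ is the area of the boundary of the cap. We have $I(t)=I(1-t)$ and
\begin{equation}\label{eq:Iprime}
I'(t)=(d-1)\lambda(t)/c_d,
\end{equation}
so $I$ is concave. If $(N_0,N)$ is a standard Gaussian vector in $\R\times\R^d$, then
\[
Z:=N_0/\|N\|\qquad\text{satisfies}\qquad\PP[Z>\lambda(t)]=t.
\]
Note that $\sqrt d\,Z$ has Student's distribution with $d$ degrees of freedom.

A uniform point $X$ of a cap with centre $e$ and radius $\alpha<\pi/2$ lies close to the rim. More precisely, $(\log f)'\leq-(d-2)\cos\alpha/\sin^2\alpha$ on $[\cos\alpha,1)$. Hence, with $\mathcal E$ a standard exponential variable,
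\begin{equation}\label{eq:overshoot}
0\leq\langle X,e\rangle-\cos\alpha\leq\frac{\sin^2\alpha}{(d-2)\cos\alpha}\,\mathcal E\qquad\text{in the stochastic order.}
\end{equation}

\subsection{Random Voronoi tessellations}

Let $X_1,\ldots,X_q$, $q\geq2$, be independent uniform points of $\Sp^d$, and let $C_1,\ldots,C_q$ be their Voronoi cells. We write $V_d(q):=\E\Per(C_1,\ldots,C_q)$. Let $\beta_d$ be the mean Euclidean distance of two independent uniform points of $\Sp^{d-1}$. From $1-u/2-u^2/2\leq\sqrt{1-u}\leq1-u/2$ for $|u|\leq1$ we get
\[
1\leq\sqrt2\,\Big(1-\frac1{2d}\Big)\leq\beta_d\leq\sqrt2.
\]
The next statement is a routine computation.

\begin{proposition}\label{prop:voronoi}
Let $Z_1,\ldots,Z_q$ be independent copies of $Z$. Then
\begin{equation}\label{eq:V}
V_d(q)=\beta_d\binom q2\int_0^1I(t)(1-t)^{q-2}\,\dd t=\frac{\beta_d(d-1)}{2c_d}\,\E\max_{i\leq q}Z_i.
\end{equation}
Moreover,
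\begin{equation}\label{eq:Vbounds}
\frac{q\,I(1/q)}{16}\leq V_d(q)\leq\frac{q\,I(1/q)}{\sqrt2}.
\end{equation}
\end{proposition}

\begin{proof}
Almost surely, the area of $C_1\cap C_2$ is the limit as $\varepsilon\downarrow0$ of
\[
\frac{\|X_1-X_2\|}{2\varepsilon c_d}\;\sigma\big\{y:|\langle X_1-X_2,y\rangle|<\varepsilon,\ \langle X_j,y\rangle\leq\langle X_1,y\rangle\text{ for }j\geq3\big\}.
\]
This expression is at most $1$ because $f\leq c_d$, so we may take expectations before the limit. By rotational invariance we may then fix $y=e$. Using \eqref{eq:density}, we find that the expected area is
\[
\frac{\beta_d}{c_d}\int_{-1}^1\sqrt{1-h^2}\,f(h)^2\Big(\int_{-1}^hf\Big)^{q-2}\dd h.
\]
The substitution $h=\cos\alpha(t)$ gives the first formula. Integration by parts and \eqref{eq:Iprime} give the second, since $\E\max_iZ_i=q\int_0^1\lambda(t)(1-t)^{q-1}\dd t$.

The first formula reads $V_d(q)=\frac12\beta_d\,q\,\E I(T)$, where $T$ has density $(q-1)(1-t)^{q-2}$ and mean $1/q$. Jensen's inequality yields the upper bound in \eqref{eq:Vbounds}. The event $\{1/(4q)\leq T\leq3/4\}$ has probability at least $1/2$, and on it $I(T)\geq I(1/q)/4$ by concavity. This yields the lower bound.
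\end{proof}

\subsection{Adjusting the volumes}

Voronoi cells have random volumes. The following proposition bounds the cost of correcting them. A \emph{zone} is a set of the form $\{x\in\Sp^d:a\leq\langle x,e\rangle\leq b\}$, the whole sphere included.

\begin{proposition}\label{prop:cut}
Let $q\geq2$ be an integer, let $B$ be a zone, and let $v_1,\ldots,v_k\geq1/q$ have sum $\sigma(B)$. Then $B$ can be divided into cells of measures $v_1,\ldots,v_k$ so that the walls in the interior of $B$ have area at most
\[
\sigma(B)\Big(V_d(q)+\frac6{\sin\alpha(1/q)}\Big).
\]
\end{proposition}

\begin{proof}
Take the random cells $C_1,\ldots,C_q$ and an independent uniform point $u\in\Sp^d$. Order the points $x\in B$ first by the index of their cell and then by $\langle x,u\rangle$. Sending $x$ to the measure of its predecessors gives a measure-preserving map from $B$ to a circle of length $\sigma(B)$. Divide this circle into arcs of lengths $v_1,\ldots,v_k$, rotate the division uniformly at random, and take preimages.

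The walls obtained in this way are of two kinds. The first are parts of Voronoi walls, of expected area at most $\sigma(B)V_d(q)$. The second are $k$ sections of the form $B\cap C_j\cap\{\langle x,u\rangle=r\}$. Let $p_j$ be the density of $\langle x,u\rangle$ under the restriction of $\sigma$ to $B\cap C_j$. By the coarea formula, such a section has area at most $p_j(r)/c_d$. Each cut is uniform on the circle and $k/\sigma(B)\leq q$. Averaged over the rotation, the total area of the sections is therefore at most $(q/c_d)\sum_j\int p_j^2$. Now,
\[
\int p_j^2=\lim_{\varepsilon\downarrow0}\frac1{2\varepsilon}\,(\sigma\otimes\sigma)\big\{(x,x')\in(B\cap C_j)^2:|\langle x-x',u\rangle|<\varepsilon\big\},
\]
and $\PP[|\langle x-x',u\rangle|<\varepsilon]\leq2\varepsilon c_d/\|x-x'\|$. We apply Fatou's lemma, drop the condition $x'\in B$, and use rotational invariance. The expected area of the sections is then at most $\sigma(B)D$, where
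\[
D:=q^2\,\E\int_{C_1}\int_{C_1}\frac{\sigma(\dd x)\,\sigma(\dd x')}{\|x-x'\|}.
\]

Up to a rotation, $C_1$ is distributed as the cell of $e$ among $q-1$ further uniform points \cite[Proposition 2.1]{KT}. Let $x,x'$ have geodesic distances $\alpha(t)\geq\alpha(t')$ from $e$. They both lie in this cell with probability at most $(1-t)^{q-1}$. Moreover, $\|x-x'\|\geq\|w\sin\alpha(t)-b\|$, where $w\sin\alpha(t)$ and $b$ are the projections of $x$ and $x'$ onto $e^\perp$. The mean of $\|w\sin\alpha(t)-b\|^{-1}$ over $w\in\Sp^{d-1}$ is a radial superharmonic function of $b\in\R^d$, since $d\geq3$. It is thus maximal at $b=0$, and
\[
D\leq2q^2\int_0^1\frac{t(1-t)^{q-1}}{\sin\alpha(t)}\,\dd t.
\]
Concavity and symmetry of $I$ imply $\sin\alpha(t)\geq\min\{1,qt,q(1-t)\}\sin\alpha(1/q)$. Consequently,
\begin{align*}
D\sin\alpha(1/q)&\leq2q^2\int_0^1t(1-t)^{q-1}\Big(1+\frac1{qt}+\frac1{q(1-t)}\Big)\dd t\\
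&=2\Big(\frac q{q+1}+1+\frac1{q-1}\Big)\leq6.
\end{align*}
Some realization has wall area at most the expectation, and the claim follows.
\end{proof}

\subsection{Reduction to Gaussian space}

Let $\gamma$ be the standard Gaussian measure on $\R^n$. For a partition of $\R^n$, let $\Per_\gamma$ be the integral of the Gaussian density over the union of its walls. Let $\Phi$ be the standard normal distribution function. For real $x\geq1$, let $m(x)\geq0$ be the mean of the distribution function $\Phi^x$. If $x$ is an integer, this is the expected maximum of $x$ independent standard normal variables. Put $F(0):=0$ and
\[
F(t):=t\,m(1/t)=t\int_0^\infty\big(1-\Phi(r)^{1/t}-\Phi(-r)^{1/t}\big)\,\dd r,\qquad0<t\leq1.
\]
The function $F$ is continuous and non-negative. It is concave because $t\mapsto te^{-a/t}$ is convex for $a>0$. The next result combines \cite[Theorem 1.1]{MN} with an estimate from \cite[Section 2.1]{NS}, whose short derivation we recall.

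\begin{proposition}[Milman--Neeman, Novaga--Song]\label{prop:gauss}
Every partition $\cA=(A_1,\ldots,A_q)$ of $\R^n$ satisfies $\sqrt2\,\Per_\gamma(\cA)\geq\sum_iF(\gamma(A_i))$. Equality holds for the Voronoi cells of the vertices of a regular simplex centred at the origin.
\end{proposition}

\begin{proof}
We may assume that $q\geq2$ and that all $v_i:=\gamma(A_i)$ are positive. Taking a product with another Gaussian space, we may also assume $n\geq q$. The theorem of \cite{MN} then states that the perimeter is minimized by the cells $\{x:x_i+b_i=\max_{j\leq q}(x_j+b_j)\}$, with the $b_j$ chosen so that the measures are $v_i$. Let $\xi$ be standard Gaussian and let $j_0$ be the index of the cell containing it. Gaussian integration by parts on each cell shows that the minimal perimeter is $\E\xi_{j_0}/\sqrt2$.

Let $j_1$ be the index minimizing $-v_i^{-1}\log\Phi(\xi_i)$. Then $\PP[j_1=i,\ \xi_i\leq r]=v_i\Phi(r)^{1/v_i}$. In particular, $j_0$ and $j_1$ have the same law. Since $\xi_{j_0}+b_{j_0}\geq\xi_{j_1}+b_{j_1}$, we get $\E\xi_{j_0}\geq\E\xi_{j_1}=\sum_iF(v_i)$. For equal measures, $j_0=j_1$.
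\end{proof}

The Gaussian area of the cone over a hypersurface of $\Sp^d$ is proportional to the area of that hypersurface. A great subsphere shows that the factor is $1/\sqrt{2\pi}$. Hence every partition of $\Sp^d$ satisfies
\begin{equation}\label{eq:cone}
\Per(\cA)\geq\sqrt\pi\sum_iF(\sigma(A_i)).
\end{equation}
In particular, we recover the known bound
\begin{equation}\label{eq:simplex}
P_d(q)\geq\sqrt\pi\,m(q),\qquad\text{with equality if }q\leq d+2.
\end{equation}
Our main estimate is a version of \eqref{eq:cone} which takes the dimension into account. Its parameter $R$ is a magnification factor. We prove it in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:lower}
Let $d\geq10$ and $R\geq1$, and let $\cA$ be a partition of $\Sp^d$. Let $(A_i)_{i\in S}$ be some of its cells of positive measure, and let $s_i$, $i\in S$, be numbers with
\[
d^{-1/2}\leq s_i\leq\min\{1,\lambda(\sigma(A_i))/R\}.
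\]
Then
\[
\Per(\cA)\geq\sqrt{\pi d}\;R\sum_{i\in S}\sigma(A_i)\,s_i\Big(1-Cs_i^2-\frac C{ds_i^2}\Big).
\]
\end{theorem}

\section{Asymptotic formulae and special cases}

\subsection{Small caps}

For real $q\geq2$ we write
\[
L:=\min\{d,\log q\},\qquad\Lambda=\Lambda(q):=\sqrt{q^{2/d}-1}.
\]
We shall use the elementary inequalities
\begin{equation}\label{eq:elementary}
d\Lambda^2\geq2\log q,\qquad1-q^{-2/d}\geq cL/d.
\end{equation}
By the second one, multiplying $q^{2/d}$ by $1+O(1/d)$ multiplies $\Lambda^2$ by $1+O(1/L)$.

\begin{lemma}\label{lem:caps}
Put $\alpha=\alpha(1/q)$ and $\lambda=\lambda(1/q)$. Then $q\sin^d\alpha\geq c\sqrt L$. If $L$ exceeds a suitable absolute constant, then $d\lambda^2\geq\log q$ and
\[
\Big(1-\frac{C\log L}L\Big)\Lambda\leq\lambda\leq\Lambda,\qquad q\,I(1/q)=\sqrt{2\pi d}\,\lambda\,\big(1+O(1/L)\big).
\]
\end{lemma}

\begin{proof}
Let $Q:=q\sin^d\alpha$, and let $X$ be uniform in the cap with centre $e$ and radius $\alpha$. Integrating $hf(h)$ gives
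\begin{equation}\label{eq:Q}
Q=(d/c_d)\,\E\langle X,e\rangle.
\end{equation}
The right-hand side increases as the cap shrinks, and it equals $2$ for a hemisphere. Thus $Q\geq2$. It follows that $\sin^2\alpha\geq q^{-2/d}$ and $d\cos^2\alpha\leq2L$. Put $u:=\max\{\cos\alpha,d^{-1/2}\}$. The same monotonicity and \eqref{eq:overshoot} give $\E\langle X,e\rangle\leq u+1/((d-2)u)$, whence $Q\leq C\sqrt L$. Since $1+\lambda^2=(q/Q)^{2/d}$, we obtain from \eqref{eq:elementary} that
\[
0\leq1-\frac{\lambda^2}{\Lambda^2}=\frac{1-Q^{-2/d}}{1-q^{-2/d}}\leq\frac{C\log Q}L.
\]
For large $L$ this proves the assertions on $\lambda$. It also gives $d\cos^2\alpha=d\lambda^2/(1+\lambda^2)\geq L/2$, so that $Q\geq c\sqrt L$ by \eqref{eq:Q}. For bounded $L$ this last bound follows from $Q\geq2$. Finally, $qI(1/q)=Q/\sin\alpha$, and \eqref{eq:Q} and \eqref{eq:overshoot} show that this is $(d/c_d)\lambda(1+O(1/(d\lambda^2)))$.
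\end{proof}

For large $L$, apply Theorem~\ref{thm:lower} with $s_i=s:=\min\{\lambda,d^{-1/4}\}$ and $R=\lambda/s$. Since $\lambda(\,\cdot\,)$ is decreasing, every partition satisfies
\begin{equation}\label{eq:smallcells}
\Per(\cA)\geq\Big(1-\frac C{\sqrt d}-\frac C{\log q}\Big)\sqrt{\pi d}\;\lambda(1/q)\sum_{i:\,\sigma(A_i)\leq1/q}\sigma(A_i).
\end{equation}

\subsection{Cells of equal volume}

\begin{theorem}\label{thm:equal}
For all integers $d\geq3$ and $q\geq2$,
\begin{equation}\label{eq:main}
1-\frac C{\sqrt d}\leq\frac{P_d(q)}{V_d(q)}\leq1+\frac C{\sqrt{\min\{d,\log(dq)\}}}.
\end{equation}
In particular, $P_d(q)/V_d(q)\to1$ as $d\to\infty$, uniformly in $q$. Moreover, as $L\to\infty$,
\begin{equation}\label{eq:explicit}
P_d(q)=\big(1+O(L^{-1/2})\big)\frac{q\,I(1/q)}{\sqrt2}=\big(1+O(L^{-1/2})\big)\sqrt{\pi d\,(q^{2/d}-1)}.\end{equation}
\end{theorem}

The proof uses a comparison of $Z$ with a normal variable, which is needed again in Section~\ref{sec:proof}. Let
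\[
H(z):=\Phi^{-1}(\PP[Z\leq z]),\qquad\psi(z):=\begin{cases}\arctan z,&z\geq0,\\ z,&z\leq0.\end{cases}
\]
The function $\psi$ is twice continuously differentiable, with $0<\psi'\leq1$, $|\psi''|\leq1$ and $\psi(z)\geq z-z_+^3/3$. Here $z_\pm:=\max\{\pm z,0\}$.

\begin{lemma}\label{lem:score}
For all $z\in\R$ we have $H(z)\geq\sqrt{d-1}\,\psi(z)-z_-/\sqrt d$.
\end{lemma}

\begin{proof}
The density of $\arctan Z$ is proportional to $\cos^{d-1}\theta$. Its ratio to $\exp(-(d-1)\theta^2/2)$ decreases in $|\theta|$. Both functions are even, so $H(z)\geq\sqrt{d-1}\arctan z$ for $z\geq0$. For $z\leq0$, the convexity of $\Phi$ on the negative axis gives $\PP[Z\leq z]=\E\Phi(z\|N\|)\geq\Phi(z\sqrt d)$. It remains to note that $\sqrt d-\sqrt{d-1}\leq1/\sqrt d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equal}]
Put $Z^*:=\max_{i\leq q}Z_i$. By \eqref{eq:V},
\begin{equation}\label{eq:VZ}
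V_d(q)=\big(1+O(1/d)\big)\sqrt{\pi d}\;\E Z^*.
\end{equation}
We begin with the upper bound. By \eqref{eq:Vbounds} and Lemma~\ref{lem:caps}, $V_d(q)\sin\alpha(1/q)\geq c\sqrt L$. Proposition~\ref{prop:cut} with $B=\Sp^d$ therefore yields
\begin{equation}\label{eq:upper}
P_d(q)\leq\big(1+CL^{-1/2}\big)V_d(q).
\end{equation}
This suffices if $q>d+2$. Conditioning on the numerators of the $Z_i$ and applying Jensen's inequality shows that $\E Z^*\geq m(q)/\sqrt d$. For $q\leq d+2$, the upper bound thus follows from \eqref{eq:simplex} and \eqref{eq:VZ}.

For the lower bound we may assume that $d$ is large. If $\log q\geq\sqrt d$, it follows from \eqref{eq:smallcells}, \eqref{eq:Vbounds} and Lemma~\ref{lem:caps}. Suppose that $\log q<\sqrt d$. The variables $H(Z_i)$ are standard normal, so Lemma~\ref{lem:score} gives
\[
m(q)=\E H(Z^*)\geq\sqrt{d-1}\,\big(\E Z^*-\tfrac13\E(Z^*_+)^3\big)-\E|Z|/\sqrt d.
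\]
The moments of the normal and chi distributions show that $\E|Z|^p\leq(Cp/d)^{p/2}$ for $1\leq p\leq d/2$. With $p=3+\log q$ we get
\[
\E(Z^*_+)^3\leq(q\,\E|Z|^p)^{3/p}\leq C\big(d^{-1}\log q\big)^{3/2}.
\]
Since $m(q)\geq c\sqrt{\log q}$, it follows that $\sqrt d\,\E Z^*\leq(1+Cd^{-1}\log q)\,m(q)$. Together with \eqref{eq:simplex} and \eqref{eq:VZ}, this proves \eqref{eq:main}.

In \eqref{eq:explicit}, the upper estimate follows from \eqref{eq:upper} and \eqref{eq:Vbounds}, and the lower estimate from \eqref{eq:smallcells}. Lemma~\ref{lem:caps} converts both into the stated forms.
\end{proof}

\begin{remark}
Suppose that $d^{-1}\log q\to a\in(0,\infty)$ as $d\to\infty$. Then
\[
P_d(q)/\sqrt{\pi d}\longrightarrow\sqrt{e^{2a}-1}.
\]
For the same ratio, the isoperimetric inequality gives the asymptotic lower bound $\sqrt{(e^{2a}-1)/2}$, and \eqref{eq:simplex} gives $\sqrt{2a}$. Both are strictly smaller for every $a$.
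\end{remark}

\subsection{Cells of unequal volume}

\begin{theorem}\label{thm:unequal}
Fix $a>0$. As $\eta\to0$,
\[
P_d(v)=\frac{1+o(1)}{\sqrt2}\sum_iI(v_i),
\]
uniformly in $d$ and in all probability vectors $v$ with $e^{-ad}\leq v_i\leq\eta$ for every $i$.
\end{theorem}

\begin{proof}
In this proof, constants may depend on $a$. Put $\ell:=\log(1/\eta)$. Then $\ell\leq ad$, so $d\to\infty$. By Lemma~\ref{lem:caps}, the numbers $\lambda_i:=\lambda(v_i)$ satisfy $d^{-1}\log(1/v_i)\leq\lambda_i^2\leq e^{2a}$, and it suffices to show that $P_d(v)$ is asymptotic to
\[
W:=\sqrt{\pi d}\,\sum_iv_i\lambda_i.
\]
Theorem~\ref{thm:lower} with $R=\ell^{1/4}$ and $s_i=\lambda_i/R$ gives $P_d(v)\geq(1-C\ell^{-1/2})W$.

For the converse, fix $0<\varepsilon<1$ and put $\ell_j:=(1+\varepsilon)^j\ell$ and $q_j:=\lceil e^{\ell_j}\rceil$. For $j\geq0$, let the $j$th group consist of the indices $i$ with $\ell_{j-1}<\log(1/v_i)\leq\ell_j$, and let $M_j$ be the sum of these $v_i$. Only groups with $\ell_j\leq2ad$ occur. Divide $\Sp^d$ into consecutive zones of measures $M_0,M_1,\ldots$, and apply Proposition~\ref{prop:cut} to the $j$th zone with $q=q_j$. As in \eqref{eq:upper}, the walls inside this zone have area at most $(1+o(1))\sqrt{\pi d}\,\Lambda(q_j)M_j$. For $i$ in the $j$th group, $\Lambda(q_j)\leq(1+C\varepsilon+o(1))\lambda_i$. The walls inside the zones thus contribute at most $(1+C\varepsilon+o(1))W$.

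The walls between the zones have area at most $\sum_{j\geq1}I(D_j)$, where $D_j:=\sum_{k\geq j}M_k$ and $I(0)=I(1)=0$. By concavity, $I(D)\leq I(u)(1+D/u)$ for $u\leq1/2$. We take $u=\exp(-\sqrt{\ell_j})$, for which $I(u)\leq Cu\ell_j^{1/4}$ by Lemma~\ref{lem:caps}. With $C_\varepsilon$ depending also on $\varepsilon$, this gives
\[
\sum_{j\geq1}I(D_j)\leq C\sum_{j\geq1}\ell_j^{1/4}\big(D_j+e^{-\sqrt{\ell_j}}\big)\leq C_\varepsilon\sum_kM_k\ell_k^{1/4}.
\]
This is $o(W)$, because $W\geq c\sum_kM_k\ell_k^{1/2}$. Letting $\varepsilon\downarrow0$ finishes the proof.
\end{proof}

\subsection{Gaussian space}

Let $P^\gamma_d(q)$ be the infimum of $\Per_\gamma$ over all partitions of $\R^d$ into $q$ cells of Gaussian measure $1/q$. By \cite{MN}, it equals $m(q)/\sqrt2$ for $q\leq d+1$. The following result needs no relation between $q$ and $d$.

\begin{theorem}\label{thm:gauss}
As $\min\{d,q\}\to\infty$,
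\[
P^\gamma_d(q)=(1+o(1))\sqrt{\frac d2\,\big(q^{2/d}-1\big)}.
\]
\end{theorem}

\begin{proof}
Let $k:=\lfloor q^{1/d}\rfloor$, and write $q=q_1+\ldots+q_k$ with $q_j\in\{\lfloor q/k\rfloor,\lceil q/k\rceil\}$. Each $q_j$ is within a factor $4$ of $q^{1-1/d}$, and hence
\[
q_j^{2/(d-1)}-1=(1+O(1/L))\Lambda^2.
\]
Divide $\R^d$ into $k$ concentric shells of measures $q_j/q$. Then divide the $j$th shell by the cones over a nearly optimal partition of $\Sp^{d-1}$ into $q_j$ equal cells. The Gaussian area of the conical walls is a convex combination of the perimeters of these partitions, divided by $\sqrt{2\pi}$. By \eqref{eq:explicit}, it is $(1+o(1))\sqrt{d/2}\,\Lambda$. The chi densities are uniformly bounded, so the spheres between the shells contribute at most $C(k-1)\leq C\Lambda$. This proves the upper bound.

For the lower bound, fix $K>0$. On the zone $B:=\{(x_0,x')\in\Sp^d:|x_0|\leq K/\sqrt d\}$ define the embedding
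\[
\Psi(x_0,x'):=\sqrt d\,\Big(1+\frac{x_0}{\sqrt2}\Big)\frac{x'}{\|x'\|}\in\R^d.
\]
Its derivative has operator norm at most $(1+o(1))\sqrt d$. The density of $\sqrt d\,x_0$ under $\sigma$ and that of $\sqrt2(\|N\|-\sqrt d)$ both converge locally uniformly to the standard normal density. Therefore the image of $\sigma|_B$ has density $1+o(1)$ with respect to $\gamma$, uniformly on $\Psi(B)$. By the area formula, $\Psi$ maps a hypersurface of area $b$ to one of Gaussian area at least
\[
(1-o(1))\,c_d\,b/\sqrt d=(1-o(1))\,b/\sqrt{2\pi}.
\]

Take a partition $\cA$ of $\R^d$ into $q$ cells of equal measure. Pull it back to $B$ and add $\Sp^d\setminus B$ as one more cell. The resulting partition of $\Sp^d$ has perimeter at most $(1+o(1))\sqrt{2\pi}\Per_\gamma(\cA)+2$. Eventually, all its cells in $B$ have measure at most $2/q$. Moreover, $\sigma(B)\to2\Phi(K)-1$, and $\lambda(2/q)=(1+o(1))\Lambda$ by Lemma~\ref{lem:caps} and \eqref{eq:elementary}. Thus \eqref{eq:smallcells}, with $q/2$ in place of $q$, yields
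\[
(1+o(1))\sqrt{2\pi}\,P^\gamma_d(q)+2\geq\big(2\Phi(K)-1-o(1)\big)\sqrt{\pi d}\,\Lambda.
\]
Since $\sqrt d\,\Lambda\to\infty$ and $K$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:proof}

\subsection{Preliminaries}

Put $\tau:=\sqrt{1-R^{-2}}$. For $y\in\Sp^d$, define the M\"obius transformation $M_y$ of $\Sp^d$ through its inverse:
\begin{equation}\label{eq:mobius}
M_y^{-1}(uy+w):=\frac{(\tau+u)y+w/R}{1+\tau u},\qquad w\perp y,\quad u^2+\|w\|^2=1.
\end{equation}
In stereographic coordinates with $y$ at the origin, $M_y$ is the dilation by $R(1+\tau)$. Its conformal factor at $x$ is
\[
J(x,y):=\frac1{R(1-\tau\langle x,y\rangle)}.
\]
In particular, $J(\,\cdot\,,y)^d$ is the $\sigma$-density of the image of a uniform point under $M_y^{-1}$. The kernel $J$ is symmetric, and it equals $R(1+\tau u)$ at the point \eqref{eq:mobius}. For a Borel set $A\subset\Sp^d$ we put
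\[
p_A(y):=\sigma(M_yA)=\int_AJ(x,y)^d\,\sigma(\dd x),
\]
so that $\int p_A\,\dd\sigma=\sigma(A)$. We write $A^*$ for the cap with centre $e$ and measure $\sigma(A)$. Throughout this section, $U$ and $U'$ are two different coordinates of a uniform point of $\Sp^d$.

We need the rearrangement inequality of Baernstein and Taylor \cite{BT}. For a bounded non-decreasing function $k$ on $[-1,1]$ and Borel sets $A,E\subset\Sp^d$, it states that
\begin{equation}\label{eq:BT}
\int_E\int_Ak(\langle x,y\rangle)\,\sigma(\dd x)\,\sigma(\dd y)\leq\int_{E^*}\int_{A^*}k(\langle x,y\rangle)\,\sigma(\dd x)\,\sigma(\dd y).
\end{equation}
The next lemma is a conformal counterpart of the averaging and rearrangement argument in \cite[Sections 2.1 and 2.2]{NS}.

\begin{lemma}\label{lem:average}
Every partition $\cA$ of $\Sp^d$ satisfies
\[
\Per(\cA)\geq\frac{d-2}{d-1}\,\sqrt\pi\,R\sum_i\int F(p_{A_i^*})\,\dd\sigma.
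\]
\end{lemma}

\begin{proof}
The perimeter of $M_y\cA$ is the integral of $J(\,\cdot\,,y)^{d-1}$ over the walls of $\cA$. For every $x$, the symmetry of $J$ and of the law of $U$ gives
\[
\int J(x,y)^{d-1}\sigma(\dd y)=\E\frac1{R(1+\tau U)}\leq\frac1R\,\E\frac1{1-U^2}=\frac{d-1}{(d-2)R}.
\]
We apply \eqref{eq:cone} to $M_y\cA$ and integrate over $y$. This gives the asserted inequality with $p_{A_i}$ in place of $p_{A_i^*}$.

Now let $0<r<1$ and $E:=\{p_A>r\}$. By \eqref{eq:BT},
\[
\int(p_A-r)_+\,\dd\sigma\leq\int_{E^*}(p_{A^*}-r)\,\dd\sigma\leq\int(p_{A^*}-r)_+\,\dd\sigma.
\]
The functions $p_A$ and $p_{A^*}$ have the same integral. Being continuous and concave, $F$ is a uniform limit of affine functions minus positive combinations of the functions $t\mapsto(t-r)_+$. Hence $\int F(p_A)\,\dd\sigma\geq\int F(p_{A^*})\,\dd\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

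Since $F\geq0$, we may discard the terms with $i\notin S$ in Lemma~\ref{lem:average}. It thus suffices to prove the following. Let $A$ be a cap with centre $e$ and radius $\alpha<\pi/2$, put $\lambda:=\cot\alpha$, and let $d^{-1/2}\leq s\leq\min\{1,\lambda/R\}$. Then
\begin{equation}\label{eq:goal}
\int F(p_A)\,\dd\sigma\geq\sigma(A)\,\sqrt d\,s\Big(1-Cs^2-\frac C{ds^2}\Big).
\end{equation}

We first identify the cap $M_yA$. By \eqref{eq:mobius}, it is the set of all $x\in\Sp^d$ with $\langle x,n\rangle\geq b$, where
\begin{align*}
n&:=R\big(\langle y,e\rangle-\tau\cos\alpha\big)y+e-\langle y,e\rangle y,\\
b&:=R\big(\cos\alpha-\tau\langle y,e\rangle\big).
\end{align*}
Since $\|n\|^2-b^2=\sin^2\alpha$, the cotangent of its radius is
\[
z(y):=\frac{R(\cos\alpha-\tau\langle y,e\rangle)}{\sin\alpha}.
\]
In other words, $p_A(y)=\PP[Z>z(y)]$.

Next we use the inequality $m(1/t)\geq\Phi^{-1}(1-t)$, which was noted in \cite{NS}. Indeed, if $G$ has distribution function $\Phi^{1/t}$, then $\log\Phi(\E G)\geq\E\log\Phi(G)=-t$, because $\log\Phi$ is concave. Let $X$ be uniform in $A$. Given $X$, let $Y$ have density $J(X,\,\cdot\,)^d$. Then $Y$ has density $p_A/\sigma(A)$, and so
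\begin{equation}\label{eq:toscore}
\int F(p_A)\,\dd\sigma=\sigma(A)\,\E m\big(1/p_A(Y)\big)\geq\sigma(A)\,\E H(z(Y)).
\end{equation}

To describe $z(Y)$, we represent $Y$ as the image under $M_X^{-1}$ of an independent uniform point. With $h:=\langle X,e\rangle$, formula \eqref{eq:mobius} allows us to write
\[
\langle Y,e\rangle=\frac{(\tau+U)h+R^{-1}\sqrt{1-h^2}\,U'}{1+\tau U},
\]
where $(U,U')$ is independent of $X$. Using $1+\tau U-\tau(\tau+U)=R^{-2}$, we obtain
\begin{equation}\label{eq:zY}
z(Y)=\frac{\lambda/R-\zeta(\tau+U)-\kappa U'}{1+\tau U},
\end{equation}
where
\[
\zeta:=\frac{R\tau(h-\cos\alpha)}{\sin\alpha}\geq0,\qquad\kappa:=\frac{\tau\sqrt{1-h^2}}{\sin\alpha}\in[0,1].
\]
By \eqref{eq:overshoot} and $R/\lambda\leq1/s$, the variable $\zeta$ is stochastically dominated by $\mathcal E/((d-2)s)$. Since $ds^2\geq1$, this implies
\[
\E\zeta\leq\frac C{ds},\qquad\E\zeta^2\leq\frac Cd.
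\]

Let $\tilde z$ be the right-hand side of \eqref{eq:zY} with $\lambda/R$ replaced by $s$, so that $z(Y)\geq\tilde z$. We have $\E(1+\tau U)^{-1}\geq1$ and $|\tau+U|\leq1+\tau U$, and $U'$ is symmetric given $(X,U)$. Hence
\[
\E\tilde z\geq s-\frac C{ds},\qquad|\tilde z-s|\leq\zeta+\frac{|U|+|U'|}{1-|U|}.
\]
From \eqref{eq:density} we get $\E U^4\leq3/d^2$ and, for $d\geq10$,
\[
\E(1-|U|)^{-4}\leq16\,\E(1-U^2)^{-4}=16\prod_{j=1}^4\frac{d+1-2j}{d-2j}\leq C.
\]
The Cauchy--Schwarz inequality now gives $\E(\tilde z-s)^2\leq C/d$. In particular, $\E\tilde z_-\leq C/\sqrt d$. Expanding $\psi$ at $s$, we find that
\[
\E\psi(\tilde z)\geq\psi(s)+\psi'(s)\,\E(\tilde z-s)-\tfrac12\E(\tilde z-s)^2\geq s-\frac{s^3}3-\frac C{ds}.
\]
As $H$ is increasing, Lemma~\ref{lem:score} yields
\[
\E H(z(Y))\geq\sqrt{d-1}\,\E\psi(\tilde z)-\frac Cd\geq\sqrt d\,s\Big(1-Cs^2-\frac C{ds^2}\Big).
\]
Inserting this into \eqref{eq:toscore} gives \eqref{eq:goal}, and Theorem~\ref{thm:lower} follows.\hfill$\Box$

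\begin{thebibliography}{99}

\bibitem{BT} A.~Baernstein II and B.~A.~Taylor, Spherical rearrangements, subharmonic functions, and $*$-functions in $n$-space, \emph{Duke Math. J.} 43 (1976), 245--268.

\bibitem{CoxFlikkema} S.~J.~Cox and E.~Flikkema, The minimal perimeter for $N$ confined deformable bubbles of equal area, \emph{Electron. J. Combin.} 17 (2010), R45.

\bibitem{Engelstein} M.~Engelstein, The least-perimeter partition of a sphere into four equal areas, \emph{Discrete Comput. Geom.} 44 (2010), 645--653.

\bibitem{HalesPlane} T.~C.~Hales, The honeycomb conjecture, \emph{Discrete Comput. Geom.} 25 (2001), 1--22.

\bibitem{HalesSphere} T.~C.~Hales, The honeycomb problem on the sphere, arXiv:math/0211234.

\bibitem{HHRT} J.~H\"orrmann, D.~Hug, M.~Reitzner and C.~Th\"ale, Poisson polyhedra in high dimensions, \emph{Adv. Math.} 281 (2015), 1--39.

\bibitem{KT} Z.~Kabluchko and C.~Th\"ale, The typical cell of a Voronoi tessellation on the sphere, arXiv:1911.07221.

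\bibitem{Maggi} F.~Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{Masters} J.~D.~Masters, The perimeter-minimizing enclosure of two areas in $S^2$, \emph{Real Anal. Exchange} 22 (1996/97), 645--654.

\bibitem{MN} E.~Milman and J.~Neeman, The Gaussian double-bubble and multi-bubble conjectures, \emph{Ann. of Math.} 195 (2022), 89--206.

\bibitem{MNsphere} E.~Milman and J.~Neeman, The structure of isoperimetric bubbles on $\R^n$ and $\Sp^n$, arXiv:2205.09102.

\bibitem{MNquintuple} E.~Milman and J.~Neeman, Plateau bubbles and the quintuple bubble theorem on $\Sp^n$, arXiv:2307.08164.

\bibitem{NS} M.~Novaga and L.~Song, Asymptotic isoperimetry for parallelohedra, arXiv:2611.34898.

\bibitem{Kelvin} W.~Thomson (Lord Kelvin), On the division of space with minimum partitional area, \emph{Acta Math.} 11 (1887), 121--134.

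\end{thebibliography}

\end{document}
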